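\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Couplings and harmonic functions on $\RCD(K,\infty)$ spaces]
{Couplings and the Lipschitz regularity of harmonic functions on $\RCD(K,\infty)$ spaces}
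\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that harmonic functions on open subsets of any $\RCD(K,\infty)$ space are locally Lipschitz continuous. This answers an open question, which asked only for continuity. The obstacle is that the measure need not be doubling and the space need not be locally compact. Our estimates depend on the measure only through the volume ratio of two concentric balls, and this dependence has the optimal order. We also construct a compact non-branching $\CD(K,\infty)$ space carrying a bounded discontinuous harmonic function, so the Riemannian assumption cannot be dropped. Applications include the regularity of local solutions to the heat equation, the strong minimum principle and, on locally compact spaces, Harnack's inequality.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Cheng and Yau \cite{CY} in the 1970s, it has been known that a lower bound on the Ricci curvature controls the gradient of a harmonic function. Such bounds were later given a meaning on metric measure spaces by the condition $\CD(K,N)$ of Lott, Villani and Sturm \cite{LV,St}, and by its Riemannian version $\RCD(K,N)$, see \cite{AGS}. If the dimension bound $N$ is finite, the measure is locally doubling and supports a Poincar\'e inequality \cite{Ra}. Harmonic functions are then H\"older continuous on $\CD(K,N)$ spaces \cite{KS} and Lipschitz continuous on $\RCD(K,N)$ spaces \cite{KRS,Ji,Ke}. For $N=\infty$, the global heat semigroup is well understood, but the basic local problem has remained open. In \cite[Open question 4.10]{Vi}, Violo asks whether a harmonic function on an open subset of an $\RCD(K,\infty)$ space has a continuous representative.

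We show in Theorem \ref{main} that the answer is yes, and that the representative is locally Lipschitz. The result is quantitative. Given concentric balls $B_{R/100}\subset B_R$, put
\begin{equation}\label{effdim}
\cN:=1+\max\{-K,0\}R^2+\log\frac{m(B_R)}{m(B_{R/100})}.
\end{equation}
Then a harmonic function on $B_R$ satisfies
\[
|u|+R|Du|\le e^{C\cN}\Big(\frac1{m(B_R)}\int_{B_R}u^2\,dm\Big)^{1/2}
\quad\text{and}\quad
|Du|\le C\frac{\sqrt{\cN}}{R}\sup_{B_R}|u|
\]
in $B_{R/100}$, with an absolute constant $C$. Thus the volume ratio at a single scale takes the place of the dimension, and both orders in $\cN$ are attained in $\R^n$. The difficulty is that nothing is known about smaller balls. Their measures may decay arbitrarily fast and their closures may fail to be compact. The iterations of De Giorgi and Moser are therefore unavailable, even for proving local boundedness.

Our starting point is the coupling method that Arroyo, Heino and Parviainen \cite{AHP}, following Luiro and Parviainen \cite{LP}, used for tug-of-war games without translation invariance. There, the values at two points are compared by moving two tokens at once. The tokens are pulled towards each other, and their random steps are coupled so that the noise does not undo the pull. Couplings were used earlier for gradient estimates on manifolds, see \cite{Cr}. We apply the idea to a token driven by the heat semigroup $P_t$ and a second token, at a \emph{macroscopic} distance $\rho$, which chases the first one. This leads to the dynamic programming principle (DPP)
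\begin{equation}\label{DPP}
w_{j+1}(x)=\sup_{d(x,y)<\eps}P_hw_j(y),\qquad w_0=g.
\end{equation}
In each round a player moves the token by less than $\eps$, and the token then diffuses for time $h$. If $h=t/n$ and $\eps=2\rho/n$, the player can catch the free token within $n$ rounds. Hence $w_n(x)$ dominates $P_tg$ on all of $B_\rho(x)$. On the other hand, \eqref{DPP} is a discretization of the heat equation with a bounded drift. Its $L^2$ growth is controlled by the energy inequality, which does not involve the dimension. In this way we pass from $L^2$ to $L^\infty$ in one step, on a ball of fixed size (Proposition \ref{maximal}).

Several ingredients come from earlier work. The coupling of the heat kernels is due to Savar\'e \cite{Sa}, and its dual form as a commutation inequality appears in \cite{Ku,BGL}. Proposition \ref{maximal} is a weighted $L^2$ relative of Wang's dimension-free Harnack inequality \cite{Wa,Li}, and the exponential weights are those of Davies \cite{Da}. To deduce local regularity from off-diagonal bounds for the semigroup is a classical device. It was developed without doubling by Bendikov and Saloff-Coste \cite{BS} and by Hou and Saloff-Coste \cite{HS}, who work on locally compact spaces and take suitable heat kernel bounds as hypotheses. Bass and Gordina \cite{BG} obtained a modulus of continuity for bounded harmonic functions of certain infinite dimensional Ornstein--Uhlenbeck processes. On smooth weighted manifolds there is a gradient estimate by Brighton \cite{Br}, whose constant depends on the dimension and on a pointwise bound for the weighted Laplacian of the distance.

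Since continuity holds on all $\CD(K,N)$ spaces with $N<\infty$, one might expect it on all $\CD(K,\infty)$ spaces. Theorem \ref{counter} shows by a barrier argument that this is false. The example is a box in a three dimensional normed space, with a log-concave measure.

In Section \ref{sec:app} we apply the estimates to local solutions of the heat equation and to eigenfunctions. We also obtain a Liouville theorem, the strong minimum principle, and Harnack's inequality on locally compact $\RCD(K,\infty)$ spaces.

\section{Preliminaries}

Let $(X,d)$ be a complete separable metric space, and let $m$ be a Borel measure that is positive and finite on every ball. Balls $B_r(x)$ are open, and we write $B_r$ when the center is fixed. The minimal weak upper gradient of $g\in W^{1,2}(X)$ is denoted by $|Dg|$. We use its standard calculus rules: locality, the chain and Leibniz rules, and lower semicontinuity.

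The space is $\CD(K,\infty)$ if any two probability measures with finite second moment and finite entropy are joined by a $W_2$-geodesic along which the entropy relative to $m$ is $K$-convex. Such a space is a length space. It is $\RCD(K,\infty)$ if in addition $W^{1,2}(X)$ is a Hilbert space. Except in Section \ref{sec:counter}, we assume that $X$ is $\RCD(K,\infty)$, and we set
\[
k:=\max\{-K,0\},\qquad t_*:=\frac1{2(1+k)}.
\]
Note that $e^{kt}\le2$ for $t\le t_*$.

The Dirichlet form $\E(g,\varphi)=\int\langle\nabla g,\nabla\varphi\rangle\,dm$, with $\E(g,g)=\int|Dg|^2dm$, generates a symmetric Markov semigroup $P_t$. We need the following facts. The first two are proved in \cite[Section 6]{AGS} and the last two in \cite{Sa}.
\begin{itemize}
\item[(P1)] If $g\in W^{1,2}(X)$ and $|Dg|\le L$ a.e., then $g$ has an $L$-Lipschitz representative.
\item[(P2)] For all $x\in X$ and $t>0$ there is a probability measure $p_t^x\ll m$ such that, for $g\in L^\infty$, the function $x\mapsto\int g\,dp^x_t$ represents $P_tg$. We always use this representative. It satisfies $\Lip(P_tg)\le t^{-1/2}\norm g_\infty$ for $t\le t_*$.
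\item[(P3)] If $g\in W^{1,2}(X)$, then $|DP_tg|\le e^{kt}P_t|Dg|$ a.e.
\item[(P4)] For all $x,z\in X$ and $t>0$ there is a probability measure on $X\times X$ with marginals $p_t^x$ and $p_t^z$ that is concentrated on $\{(x',z'):d(x',z')\le e^{kt}d(x,z)\}$. In particular, $\Lip(P_tg)\le e^{kt}\Lip(g)$ for bounded Lipschitz $g$.
\end{itemize}

\begin{definition}
Let $f\in L^\infty(B_R)$. We say that $\Delta u=f$ \emph{on the ball} $B_R$ if, for every $R'<R$, the function $u$ agrees on $B_{R'}$ with an element of $W^{1,2}(X)$ and
\[
\E(u,\varphi)=-\int f\varphi\,dm
\]
for all $\varphi\in W^{1,2}(X)$ vanishing outside $B_{R'}$. We write $\Delta u\ge f$ if instead $\E(u,\varphi)\le-\int f\varphi\,dm$ for all such $\varphi\ge0$. A function on an open set $\Omega$ is a \emph{local solution} of $\Delta u=f$ if each point of $\Omega$ is the center of a ball on which $\Delta u=f$. It is \emph{harmonic in} $\Omega$ if this holds with $f=0$.
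\end{definition}

By density, it suffices to test with Lipschitz functions. For a measurable function $g$ and $\rho>0$, define
\[
S_\rho g(x):=\esssup_{B_\rho(x)}g,\qquad S_0g:=g.
\]
The function $S_\rho g$ is lower semicontinuous. If $g$ is continuous, the essential supremum is a supremum.

\begin{lemma}\label{supball}
Let $v$ be bounded and Lipschitz, and let $a,b>0$. Then $\Lip(S_av)\le\Lip(v)$ and $S_{a+b}v=S_aS_bv$. If also $v\in W^{1,2}(X)$, then
\begin{equation}\label{firstorder}
S_av\le v+a\,S_a|Dv|\qquad\text{everywhere in }X.
\end{equation}
\end{lemma}

\begin{proof}
In a length space, $B_{a+b}(x)=\bigcup_{y\in B_a(x)}B_b(y)$. With $b=d(x,z)$ this gives
\[
S_av(z)\le S_{a+b}v(x)\le S_av(x)+b\Lip(v),
\]
which is the first claim. The second follows from the same identity for balls.

For \eqref{firstorder}, let $L>S_a|Dv|(x)$ and $B_\delta(y)\subset B_a(x)$. The function
\[
\big(\min\{v-v(y)+L\delta/2,\ L(\delta-d(y,\cdot))\}\big)_+
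\]
is continuous and has weak gradient at most $L$, so it is $L$-Lipschitz by (P1). Near $y$ it differs from $v$ by a constant. Thus $v$ is locally $L$-Lipschitz in $B_a(x)$. Every point of this ball is joined to $x$, inside the ball, by a curve of length less than $a$, and \eqref{firstorder} follows.
\end{proof}

Throughout, $\psi$ denotes a bounded $\Lambda$-Lipschitz function, and
\[
\norm g_\psi:=\|e^\psi g\|_{L^2(X)}.
\]

\begin{lemma}\label{energy}
Let $g\in L^2(X)$, $Y(t):=\norm{P_tg}_\psi$ and $Z(t):=\norm{\,|DP_tg|\,}_\psi$. For $0<t\le t_*$,
\begin{gather}
YY'\le-Z^2+2\Lambda YZ,\label{diffineq}\\
Y(t)\le e^{\Lambda^2t}\norm g_\psi,\qquad Z(t)\le2t^{-1/2}e^{2\Lambda^2t}\norm g_\psi.\label{davies}
\end{gather}
\end{lemma}

\begin{proof}
We may assume $g\ne0$, and then $Y>0$ by the spectral theorem. We have $YY'=-\E(P_tg,e^{2\psi}P_tg)$, and the Leibniz rule gives \eqref{diffineq}. The right hand side of \eqref{diffineq} is at most $\Lambda^2Y^2$, which proves the bound for $Y$.

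Moreover, $(Y^2)'\le-Z^2+4\Lambda^2Y^2$, so that $\int_0^te^{-4\Lambda^2\tau}Z(\tau)^2d\tau\le\norm g_\psi^2$. Hence $Z(\tau)\le t^{-1/2}e^{2\Lambda^2\tau}\norm g_\psi$ for some $\tau\in(0,t)$. By (P3) and the first bound in \eqref{davies}, applied to $|DP_\tau g|$, we have $Z(t)\le2e^{\Lambda^2(t-\tau)}Z(\tau)$.
\end{proof}

\subsection{The one-player game}\label{sec:game}

Fix $0<t\le t_*$, $\rho>0$ and an integer $n\ge1$, and put
\[
h:=\frac tn,\qquad\eps:=\frac{2\rho}n,\qquad\mathcal Tv:=S_\eps P_hv.
\]
The operator $\mathcal T$ acts on bounded Lipschitz functions. It is monotone, it commutes with adding constants, and $\Lip(\mathcal Tv)\le e^{kh}\Lip(v)$. The solution of \eqref{DPP} is $w_j=\mathcal T^jg$. The next lemma expresses the fact that the player can catch a free token which starts within distance $\rho$.

\begin{lemma}\label{chase}
If $g$ is bounded and Lipschitz, then $S_\rho P_tg\le\mathcal T^ng$.
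\end{lemma}

\begin{proof}
We first couple one step of the noise. Let $v$ be bounded and Lipschitz, let $d(x,z)<a$, and let $\pi$ be the measure given by (P4) at time $h$. Then
\[
P_hv(z)-P_h(S_{e^{kh}a}v)(x)=\int\big(v(z')-S_{e^{kh}a}v(x')\big)\,d\pi(x',z')\le0.
\]
Thus $S_aP_hv\le P_hS_{e^{kh}a}v$, and this is trivially true for $a=0$ as well.

Put $\rho_j:=j\eps e^{-kjh}$. We claim that $S_{\rho_j}P_{jh}g\le\mathcal T^jg$, which is clear for $j=0$. Suppose that it holds for $j$. Since $\rho_{j+1}\le\eps+e^{-kh}\rho_j$, Lemma \ref{supball} gives
\[
S_{\rho_{j+1}}P_{(j+1)h}g\le S_\eps S_{e^{-kh}\rho_j}P_hP_{jh}g\le S_\eps P_hS_{\rho_j}P_{jh}g\le\mathcal T^{j+1}g.
\]
The lemma follows because $\rho_n=2\rho e^{-kt}\ge\rho$.
\end{proof}

\section{Local regularity}\label{sec:local}

The proof of the main theorem has three steps. First, the game gives a weighted bound for $S_\rho P_t$. Second, a suitable choice of the weight shows that a source outside a ball has an exponentially small pointwise effect near the center. Third, we multiply the solution by a cut-off function and run the heat flow, so that the error made by the cut-off is a source of this kind. In this section $C$ and $c$ denote positive absolute constants.

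\begin{theorem}\label{main}
Let $(X,d,m)$ be an $\RCD(K,\infty)$ space, let $\Omega\subset X$ be open, and let $f$ be locally bounded in $\Omega$. Then every local solution of $\Delta u=f$ in $\Omega$ has a locally Lipschitz representative.

More precisely, suppose that $\Delta u=f$ on a ball $B_R$, with $u\in L^2(B_R)$ and $f\in L^\infty(B_R)$. Let $\cN$ be as in \eqref{effdim}, and put $M:=m(B_R)^{-1/2}\norm u_{L^2(B_R)}$. Then almost everywhere in $B_{R/100}$,
\begin{align}
|u|+R|Du|&\le e^{C\cN}M+CR^2\norm f_\infty,\label{est2}\\
|Du|&\le C\frac{\sqrt{\cN}}R\norm u_{L^\infty(B_R)}+C\frac R{\sqrt{\cN}}\norm f_\infty.\label{estinf}
\end{align}
If instead $u\ge0$ and $\Delta u\ge f$ on $B_R$, then $u\le e^{C\cN}M+CR^2\norm f_\infty$ a.e.\ in $B_{R/100}$.
\end{theorem}

The theorem rests on the following estimate, which is proved in Section \ref{sec:proofmax}.

\begin{proposition}\label{maximal}
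For all $g\in L^2(X)$, $\rho>0$ and $0<t\le t_*$,
\[
\big\|S_\rho|P_tg|\big\|_\psi\le\exp\Big(t\Big(\Lambda+\frac{2\rho}t\Big)^2\Big)\norm g_\psi.
\]
\end{proposition}

We first convert it into pointwise bounds. Fix a center $x_0$, let $r:=1/100$, and write
\[
\norm g_*:=\big\|\,|g|+|Dg|\,\big\|_{L^\infty(B_r)}.
\]
This is a lower semicontinuous seminorm on $W^{1,2}(X)$ with values in $[0,\infty]$, so it satisfies Minkowski's integral inequality. For a functional $G\in W^{1,2}(X)'$, we define $P_tG\in L^2(X)$ by $\int\phi\,P_tG\,dm=G(P_t\phi)$.

\begin{lemma}\label{pointwise}
Let $0<t\le t_*$.
\begin{itemize}
\item[(a)] If $g\in L^2(X)$, then $\norm{P_tg}_*\le Ce^{C/t}m(B_r)^{-1/2}\norm g_{L^2(X)}$.
\item[(b)] Suppose that $G\in W^{1,2}(X)'$ satisfies
\begin{equation}\label{faraway}
|G(\varphi)|\le A\big(\norm\varphi_{L^2(X\setminus B_{1/2})}+\norm{\,|D\varphi|\,}_{L^2(X\setminus B_{1/2})}\big)
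\end{equation}
for all $\varphi\in W^{1,2}(X)$. Then $\norm{P_tG}_*\le CAe^{-c/t}m(B_r)^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $0<\theta\le t_*$ and $g\in L^2(X)$, and put $\tilde g:=|P_\theta g|+2|DP_\theta g|$. By (P3) and \eqref{davies},
\[
|P_{2\theta}g|+|DP_{2\theta}g|\le P_\theta\tilde g,\qquad\norm{\tilde g}_\psi\le5\theta^{-1/2}e^{2\Lambda^2\theta}\norm g_\psi.
\]
For every $x\in B_r$ we have $B_r\subset B_{2r}(x)$, and hence $\norm{P_{2\theta}g}_*\le S_{2r}P_\theta\tilde g(x)$. We integrate the square of this inequality over $B_r$ and apply Proposition \ref{maximal} with $\rho=2r$. Since $\theta(\Lambda+4r/\theta)^2\le2\Lambda^2\theta+32r^2/\theta$, the result is
\begin{equation}\label{general}
\norm{P_{2\theta}g}_*\le\frac5{\sqrt{\theta\,m(B_r)}}\exp\Big(4\Lambda^2\theta+\frac{32r^2}\theta-\inf_{B_r}\psi\Big)\norm g_\psi.
\end{equation}
The choice $\psi=0$, $\theta=t/2$ proves (a).

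For (b), take $\theta=t/3$, $g=P_\theta G$ and $\psi=\Lambda(\frac12-d(x_0,\cdot))_+$. Since $\psi$ vanishes outside $B_{1/2}$, we can combine \eqref{faraway} with \eqref{davies} for the weight $-\psi$ to get
\[
\Big|\int g\phi\,dm\Big|=|G(P_\theta\phi)|\le3A\theta^{-1/2}e^{2\Lambda^2\theta}\norm\phi_{-\psi}
\]
for all $\phi\in L^2(X)$. By duality, $\norm g_\psi\le3A\theta^{-1/2}e^{2\Lambda^2\theta}$. As $P_tG=P_{2\theta}g$, the estimate \eqref{general} becomes
\[
\norm{P_tG}_*\le\frac{15A}{\theta\sqrt{m(B_r)}}\exp\Big(6\Lambda^2\theta+\frac{0.0032}\theta-0.49\Lambda\Big).
\]
For $\Lambda=1/(25\theta)$ the exponent equals $-0.0068/\theta$. Half of it absorbs the factor $1/\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $d$ by $d/R$ turns $K$ into $KR^2$ and $f$ into $R^2f$, so we may assume $R=1$. Let $0\le\eta\le1$ be $4$-Lipschitz, with $\eta=1$ on $B_{1/2}$ and $\eta=0$ outside $B_{3/4}$. For $\varphi\in W^{1,2}(X)$, the Leibniz rule gives
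\begin{equation}\label{commutator}
\begin{split}
\E(\eta u,\varphi)&=\E(u,\eta\varphi)+G(\varphi),\\
G(\varphi)&:=\int\big(u\langle\nabla\eta,\nabla\varphi\rangle-\varphi\langle\nabla\eta,\nabla u\rangle\big)\,dm.
\end{split}
\end{equation}
The functional $G$ satisfies \eqref{faraway} with
\[
A=4\norm u_{L^2(B_{3/4})}+4\norm{\,|Du|\,}_{L^2(B_{3/4})}\le Cm(B_1)^{1/2}(M+\norm f_\infty).
\]
The last step is Caccioppoli's inequality. It follows by testing with $\chi^2u$, where $\chi$ is a cut-off between $B_{3/4}$ and $B_{7/8}$, and it also holds for nonnegative subsolutions.

We take $\varphi=P_t\phi$ in \eqref{commutator}, with $\phi\in L^2(X)$ arbitrary, and use the equation. This yields
\begin{equation}\label{derivative}
-\frac d{dt}P_t(\eta u)=P_tG-P_t(\eta f),\qquad t>0.
\end{equation}
Let $T:=\min\{c,1/2\}/\cN$, with $c$ from Lemma \ref{pointwise}. Then $T\le t_*$. Since $m(B_1)\le e^{\cN}m(B_r)$, part (b) of that lemma shows that
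\[
\norm{P_tG}_*\le Ce^{-\cN}e^{\cN/2}(M+\norm f_\infty)\le C(M+\norm f_\infty)\qquad\text{for }0<t\le T.
\]
By (P2), we also have $\norm{P_t(\eta f)}_*\le2t^{-1/2}\norm f_\infty$. We integrate \eqref{derivative} over $(\delta,T)$ and let $\delta\to0$. Because $P_\delta(\eta u)\to\eta u$ in $W^{1,2}(X)$, we arrive at
\begin{equation}\label{close}
\norm{\eta u-P_T(\eta u)}_*\le CTM+C\sqrt T\norm f_\infty.
\end{equation}

It remains to bound $P_T(\eta u)$. Lemma \ref{pointwise}(a) gives $\norm{P_T(\eta u)}_*\le e^{C\cN}M$, and together with \eqref{close} this is \eqref{est2}. If $u$ is bounded, then (P2) gives $|DP_T(\eta u)|\le T^{-1/2}\norm u_{L^\infty(B_1)}$, and we obtain \eqref{estinf}. For a subsolution we restrict to $\phi\ge0$. Then \eqref{derivative} holds with $\le$ in place of equality, and the same integration bounds $u$ from above.

Finally, let $u$ be a local solution in $\Omega$. Around each point, \eqref{est2} applies on a small ball $B_R$. If $\chi$ is a Lipschitz cut-off between $B_{R/200}$ and $B_{R/100}$, then $|D(\chi u)|$ is bounded. By (P1), $u$ has a Lipschitz representative on $B_{R/200}$. These representatives agree on overlaps because $m$ has full support, and countably many of the balls cover $\Omega$.
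\end{proof}

\begin{remark}
The orders in $\cN$ cannot be improved. In $\R^n$ we have $\cN=1+n\log100$. The Poisson integral of $\operatorname{sign}x_1$ in the unit ball has gradient of size $(1+o(1))\sqrt{2n/\pi}$ at the origin, which matches \eqref{estinf}. For $u=\operatorname{Re}(x_1+ix_2)^j$ on the unit ball, $M^2\le(2j/n)^j$ and $\sup_{B_r}|u|=r^j$. With $j=\lfloor r^2n/8\rfloor$ we get $\sup_{B_r}|u|\ge2^jM$, which matches \eqref{est2}.
\end{remark}

\subsection{Proof of Proposition \ref{maximal}}\label{sec:proofmax}

We show that in each round the player's gain is paid for by the energy which the noise dissipates. There is also a discretization error. It is small but need not be square integrable, so we remove it by charging a fee in each round.

Assume first that $g\in L^2(X)$ is nonnegative, bounded and $L$-Lipschitz. With the notation of Section \ref{sec:game}, define
\[
\kappa:=3L\eps^2h^{-1/2},\qquad v_0:=g,\qquad v_{j+1}:=(\mathcal Tv_j-\kappa)_+\quad\text{for }0\le j<n.
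\]
By induction, $v_j$ is bounded, $\Lip(v_j)\le e^{kjh}L$ and $\mathcal T^jg\le v_j+j\kappa$. Hence Lemma \ref{chase} gives
\begin{equation}\label{dominate}
(S_\rho P_tg-n\kappa)_+\le v_n,\qquad\text{where }n\kappa=\frac{12L\rho^2}{\sqrt{nt}}.
\end{equation}

\subsubsection*{One round: the pointwise estimate}
Suppose that $v_j\in L^2(X)$, and let $0<\tau<h/2$. Put
\[
q:=e^{k(h-\tau)}P_{h-\tau}|DP_\tau v_j|.
\]
By (P3), $|DP_hv_j|\le q$ a.e. Since $|DP_\tau v_j|\le e^{k(jh+\tau)}L$, property (P2) shows that
\[
\Lip(q)\le2L(h/2)^{-1/2}\le3Lh^{-1/2}.
\]
We apply \eqref{firstorder} to $P_hv_j$ and obtain
\[
\mathcal Tv_j\le P_hv_j+\eps S_\eps q\le P_hv_j+\eps q+\kappa.
\]
Therefore
\begin{equation}\label{oneround}
0\le v_{j+1}\le P_hv_j+\eps e^{kh}P_{h-\tau}|DP_\tau v_j|.
\end{equation}
In particular, all the functions $v_j$ belong to $L^2(X)$.

\subsubsection*{One round: the energy estimate}
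If $v_j=0$, then $v_{j+1}=0$. Otherwise, let $Y$ and $Z$ be the functions of Lemma \ref{energy} for the initial value $v_j$. Choose $\tau\in(0,h/2)$ such that $Z(\tau)\le\frac2h\int_0^hZ$, and set
\[
b_n:=\frac{2\eps}he^{(k+\Lambda^2)h}=\frac{4\rho}te^{(k+\Lambda^2)h}.
\]
From \eqref{oneround} and \eqref{davies} we get
\[
\norm{v_{j+1}}_\psi\le Y(h)+b_n\int_0^hZ=Y(0)+\int_0^h(Y'+b_nZ).
\]
By \eqref{diffineq},
\[
Y'+b_nZ\le(2\Lambda+b_n)Z-\frac{Z^2}Y\le\Big(\Lambda+\frac{b_n}2\Big)^2Y.
\]
Using $Y\le e^{\Lambda^2h}Y(0)$ on $[0,h]$, we conclude that
\[
\norm{v_{j+1}}_\psi\le\Big(1+he^{\Lambda^2h}\Big(\Lambda+\frac{b_n}2\Big)^2\Big)\norm{v_j}_\psi.
\]

\subsubsection*{Passing to the limit}
We multiply these $n$ inequalities and let $n\to\infty$. Then $b_n\to4\rho/t$ and $n\kappa\to0$, so \eqref{dominate} and Fatou's lemma prove the claim for $g$.

For a general $g\in L^2(X)$, choose nonnegative bounded Lipschitz functions $g_i\to|g|$ in $L^2(X)$ such that $P_tg_i\to P_t|g|$ a.e. Then $S_\rho|P_tg|\le\liminf_iS_\rho P_tg_i$ everywhere, and another application of Fatou's lemma finishes the proof.\qed

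\section{Discontinuity without the Riemannian assumption}\label{sec:counter}

On a general metric measure space, let $\E(v):=\int|Dv|^2dm$. A function $u\in W^{1,2}(X)$ is called harmonic in $\Omega$ if $\E(u)\le\E(v)$ for all $v\in W^{1,2}(X)$ with $\supp(v-u)\subset\Omega$. On an $\RCD(K,\infty)$ space such a function is a local solution of $\Delta u=0$.

\begin{theorem}\label{counter}
For every $K\in\R$ there exist a compact non-branching $\CD(K,\infty)$ space $X$, an open set $\Omega\subset X$, and a bounded function that is harmonic in $\Omega$ and has no continuous representative in $\Omega$. The space $X$ is a box in $\R^3$, equipped with a strictly convex $C^1$ norm and a log-concave measure.
\end{theorem}

\begin{proof}
We use coordinates $(x,y,z)$ and a density that vanishes very fast as $y\to0$. A function is then a subsolution as soon as its flux points towards increasing $y$. We choose the norm so that this can happen for a function which decreases in $y$, and we trap a harmonic function between two discontinuous barriers.

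\emph{The norm.} The function
\[
H(a,b):=a^{10}+b^2+\int_0^1\Big[\big(b-s(1-a)\big)_+^3+\big(-b-s(1+a)\big)_+^3\Big]ds
\]
is even, strictly convex and $C^2$ on $\R^2$, and $H(0,0)=0$. Put $\Phi(\xi):=\xi_1^2+H(\xi_2,\xi_3)$, and let $F$ be the norm on $\R^3$ with unit ball $\{\Phi\le1\}$. It is strictly convex, even in $\xi_1$, and $C^2$ away from the origin. Moreover, $\nabla F(\xi)$ is a positive multiple of $\nabla\Phi(\xi/F(\xi))$.

Let $d$ be the distance induced by the norm dual to $F$. This norm is strictly convex and $C^1$ away from the origin. In particular, geodesics are segments and do not branch. With $\ell:=10^{-6}$, define
\[
X:=[-\ell,\ell]\times[0,\ell]\times[-\ell,\ell],\qquad\Omega:=(-\ell,\ell)\times[0,\ell)\times(-\ell,\ell).
\]
The set $\Omega$ is open in $X$ and contains the origin.

\emph{The barrier.} For $x,y>0$, let
\[
\varrho:=y^2e^{-2z},\qquad U:=\frac12+x-\frac{\varrho^2}x,\qquad\Sigma:=F(\nabla U)\,(\nabla F)(\nabla U).
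\]
The field $\Sigma$ is $C^1$. We claim that its second component $\Sigma_2$ is positive in $X\cap\{x,y>0\}$. Indeed,
\[
U_x=1+\frac{\varrho^2}{x^2}\ge\frac{2\varrho}x,\qquad U_y=-\frac{4\varrho^2}{xy},\qquad U_z=\frac{4\varrho^2}x,
\]
so that $|U_y|/U_x\le2\varrho/y\le4y$. Write $\nabla U/F(\nabla U)=(\xi_1,a,b)$. Then $0<\xi_1\le1$, and hence $-4y\le a<0$ and $b=y|a|$. The second term in the integral defining $H$ vanishes near such a point $(a,b)$. Consequently,
\begin{align*}
\partial_aH(a,b)&=10a^9+3\int_0^1s\big(b-s(1-a)\big)_+^2ds\\
&=10a^9+\frac{b^4}{4(1-a)^2}\ge a^4y^4\Big(\frac1{16}-10\cdot4^5y\Big)>0,
\end{align*}
which proves the claim.

\emph{The measure.} Let $Q:=X\cap\{x>0,\ y>0,\ U\ge-1\}$. On $Q$ we have $\varrho^2/x\le2$. Thus $x\ge y^4/4$ and $|\nabla U|+|\Sigma|\le Cy^{-4}$ there, and $Q\cap\{y\ge y_0\}$ is compact for every $y_0>0$.

Fix $\lambda\ge0$ so large that $V_0:=\lambda(x^2+y^2+z^2)$ is $K$-convex with respect to $d$. By compactness and the positivity of $\Sigma_2$, there is a continuous nonincreasing function $w$ on $(0,\ell]$ such that $w(y)\ge y^{-2}$ and
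\[
w(y)\Sigma_2\ge|\dv\Sigma-\nabla V_0\cdot\Sigma|\qquad\text{on }Q.
\]
Define
\[
V:=V_0+\int_y^\ell w(s)\,ds,\qquad m:=e^{-V}\mathcal L^3|_X.
\]
Then $V$ is $K$-convex, $e^{-V}\le Ce^{-1/y}$, the support of $m$ is $X$, and
\begin{equation}\label{subsol}
\dv(e^{-V}\Sigma)=e^{-V}\big(\dv\Sigma-\nabla V_0\cdot\Sigma+w\Sigma_2\big)\ge0\qquad\text{on }Q.
\end{equation}

The space $\R^3$ with any norm and the Lebesgue measure is $\CD(0,3)$, and hence $\CD(0,\infty)$, by the theorem of Cordero-Erausquin, Sturm and Villani in the concluding chapter of \cite{Vill}. The entropy of a measure $\mu$ relative to $m$ is its entropy relative to $\mathcal L^3$ plus $\int V\,d\mu$. Since Wasserstein geodesics move mass along segments and $X$ is convex, $(X,d,m)$ is $\CD(K,\infty)$. In the interior of the box the density is continuous and positive. Therefore each $v\in W^{1,2}(X)$ is locally a Euclidean Sobolev function there, with $|Dv|=F(\nabla v)$ a.e.

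\emph{Comparison.} Let $\underline u:=U$ on $Q$ and $\underline u:=-1$ on $X\setminus Q$. Let $\chi_n:=\min\{1,(ny-1)_+\}$. The functions $\chi_n\underline u$ are Lipschitz, and their energies are bounded because $e^{-V}\le Ce^{-1/y}$. Thus $\underline u\in W^{1,2}(X)$.

Let $\varphi\in W^{1,2}(X)$ be bounded and nonnegative, with support in $\Omega$. We test \eqref{subsol} with $\varphi\chi_n\min\{1,i(\underline u+1)\}$. The term in which the last factor is differentiated is nonnegative, since $\Sigma\cdot\nabla U=F(\nabla U)^2$, and we drop it. Letting $i\to\infty$ and then $n\to\infty$, and using $|\Sigma|e^{-V}\le Cy^{-4}e^{-1/y}$, we get
\[
\int_{\{\underline u>-1\}}\Sigma\cdot\nabla\varphi\,dm\le0.
\]
By the convexity of $F^2$, this implies
\begin{equation}\label{submin}
\E(\underline u)\le\E(\underline u-\varphi).
\end{equation}
Put $\overline u(x,y,z):=-\underline u(-x,y,z)$. The reflection in $x$ preserves $d$, $m$ and $\Omega$, so $\E(\overline u)\le\E(\overline u+\varphi)$ for the same class of $\varphi$. Both barriers take values in $[-1,1]$, while $\underline u=-1$ for $x\le0$ and $\overline u=1$ for $x\ge0$. Hence $\underline u\le\overline u$.

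The energy is convex and lower semicontinuous on $L^2(X)$, so it has a minimizer $u$ in the class $\{v:\underline u\le v\le\overline u\}$. To see that $u$ is harmonic in $\Omega$, let $v\in W^{1,2}(X)$ with $\supp(v-u)\subset\Omega$. After a truncation we may assume $|v|\le1$. Let $v_1:=\max\{v,\underline u\}$. By locality,
\[
\E(v_1)+\E\big(\underline u-(\underline u-v)_+\big)=\E(v)+\E(\underline u),
\]
and \eqref{submin} gives $\E(v_1)\le\E(v)$. In the same way, $v_2:=\min\{v_1,\overline u\}$ satisfies $\E(v_2)\le\E(v_1)$. Since $v_2$ lies between the barriers, $\E(u)\le\E(v_2)\le\E(v)$.

Finally, $u\ge\underline u\ge1/2$ a.e.\ on $\{x\ge\varrho\}$, and $u\le\overline u\le-1/2$ a.e.\ on $\{x\le-\varrho\}$. Both sets have positive measure in every ball centered at the origin. Thus no representative of $u$ is continuous at the origin.
\end{proof}

\section{Applications}\label{sec:app}

We return to an $\RCD(K,\infty)$ space and identify local solutions with their continuous representatives. We begin with the heat equation.

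\begin{theorem}\label{parabolic}
Let $I$ be an open interval, $f\in L^\infty(I\times B_R)$ and $u\in L^2(I;W^{1,2}(X))$. Suppose that
\[
\frac d{dt}\int u\varphi\,dm=-\E(u,\varphi)+\int f\varphi\,dm
\]
in the sense of distributions on $I$, for every $\varphi\in W^{1,2}(X)$ vanishing outside $B_R$. Then $u$ has a continuous representative on $I\times B_{R/200}$ which is Lipschitz in space, locally uniformly in time.
\end{theorem}

\begin{proof}
We may assume $R=1$. Fix $t_0\in I$ and $0<T\le t_*/3$ with $[t_0-2T,t_0+T]\subset I$. Let $\zeta$ be smooth, with $\zeta=0$ for $t\le t_0-2T$ and $\zeta=1$ for $t\ge t_0-T$. Let $\eta$ be as in the proof of Theorem \ref{main}, and let $G_\tau$ be the functional in \eqref{commutator} formed with $u(\tau)$. It satisfies \eqref{faraway} with a constant $A(\tau)$ that is square integrable in $\tau$.

The function $v:=\zeta\eta u$ solves $\partial_tv=\Delta v+\zeta'\eta u+\zeta\eta f+\zeta G_t$ in $W^{1,2}(X)'$. By the variational theory of linear evolution equations, $v$ is continuous in time with values in $L^2(X)$, and
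\[
P_\delta v(t)=\int_{t_0-2T}^tP_{t-\tau+\delta}\big(\zeta'\eta u+\zeta\eta f+\zeta G_\tau\big)\,d\tau.
\]
Let $|t-t_0|\le T/2$ and $0<\delta\le T/2$. We estimate the three terms in $\norm\cdot_*$ by Lemma \ref{pointwise}(a), by (P2) and by Lemma \ref{pointwise}(b), respectively. For the first one, note that $t-\tau\ge T/2$ wherever $\zeta'(\tau)\ne0$. It follows that $\norm{P_\delta v(t)}_*$ is bounded uniformly in $t$ and $\delta$.

By a cut-off and (P1), the functions $P_\delta v(t)$ are uniformly Lipschitz on $B_{1/200}$, and so are their $L^2$ limits $u(t)$. Since balls have positive measure, a uniformly Lipschitz family that is continuous in $L^2$ is jointly continuous.
\end{proof}

Applying the theorem to $e^{-\lambda t}u(x)$, we see that weak solutions of $\Delta u=-\lambda u$ in an open set are locally Lipschitz. The next result extends the Liouville theorem of \cite{Br} to nonsmooth and infinite dimensional spaces.

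\begin{corollary}
Let $X$ be $\RCD(0,\infty)$, and suppose that $\Delta u=0$ on every ball $B_R(x_0)$. If $\sup_{B_R(x_0)}|u|=o(\sqrt R)$ as $R\to\infty$, then $u$ is constant.
\end{corollary}

\begin{proof}
On a $\CD(0,\infty)$ space, $m(B_R(x_0))$ grows at most exponentially in $R$, see \cite[Theorem 4.24]{St}. Hence $\cN=O(R)$, and \eqref{estinf} gives $|Du|=0$ a.e.\ as $R\to\infty$. Then $u$ is constant by the argument for \eqref{firstorder}.
\end{proof}

For the strong minimum principle on $\RCD(K,N)$ spaces with $N<\infty$, see \cite{GR}.

\begin{corollary}\label{strong}
Let $\Omega$ be open and connected, and let $u\ge0$ be a local solution of $\Delta u=f$ in $\Omega$. Suppose that $f$ is locally bounded and $f\le\lambda u$ for some $\lambda\ge0$. Then either $u>0$ everywhere in $\Omega$, or $u\equiv0$.
\end{corollary}

\begin{proof}
It suffices to show that the zero set $Z$ of $u$ is open. Let $x_0\in Z$, and let $B$ be a ball centered at $x_0$ on which $u$ is a Lipschitz solution with $u\le1/2$. For $L\ge1$, put
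\[
w_L:=-\frac1L\log(u+e^{-L}).
\]
Then $0\le w_L\le1$, $w_L(x_0)=1$, and $w_L\to1_Z$ pointwise in $B$ as $L\to\infty$. Testing the equation with $\varphi/(u+e^{-L})$, where $\varphi\ge0$, gives
\[
\E(w_L,\varphi)+L\int\varphi|Dw_L|^2dm\le\frac\lambda L\int\varphi\,dm.
\]
The choice $\varphi=\chi^2$, with $\chi$ a Lipschitz cut-off, shows that $\int\chi^2|Dw_L|^2dm\to0$. By lower semicontinuity, $\chi1_Z$ has a bounded weak gradient, and by (P1) it has a continuous representative. Since $B$ is connected, $1_Z$ is a.e.\ constant on $B$.

We also have $\Delta w_L\ge-\lambda/L$ on $B$. If $1_Z=0$ a.e.\ on $B$, the subsolution estimate in Theorem \ref{main} would give $w_L(x_0)\to0$, which is false. Hence $u=0$ on $B$.
\end{proof}

\begin{theorem}\label{harnack}
Let $X$ be a locally compact $\RCD(K,\infty)$ space, let $\Omega\subset X$ be open and connected, and let $E\subset\Omega$ be compact. Then there is a constant $C_{E,\Omega}$ such that $\sup_Eu\le C_{E,\Omega}\inf_Eu$ for every nonnegative harmonic function $u$ in $\Omega$.
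\end{theorem}

\begin{proof}
Fix a ball $B\Subset\Omega$, and let $\mathcal H$ be the set of nonnegative harmonic functions in $\Omega$ with $\int_Bu\,dm=1$. We show that $\mathcal H$ is compact under locally uniform convergence. By a finite partition of unity, the equation may be tested with any element of $W^{1,2}(X)$ that has compact support in $\Omega$.

First we bound $\mathcal H$ in $L^1$ on compact sets. Let $O$ be open and connected, with $B\subset O\Subset\Omega$. Let $g\in W^{1,2}_0(O)$ be the weak solution of $g-\Delta g=1_B$ in $O$, so that $0\le g\le1$. By Theorem \ref{main} and Corollary \ref{strong}, $g$ is continuous and positive in $O$. Put $\theta(s):=\min\{1,ns\}$ and $\Theta(s):=\int_0^s\theta$. For $u\in\mathcal H$,
\[
\int(1_B-g)u\,\theta(g)\,dm=\E(g,u\theta(g))=\int u\,\theta'(g)|Dg|^2dm+\E(u,\Theta(g))\ge0,
\]
because the last term vanishes. Letting $n\to\infty$, we get $\int_Oug\,dm\le1$. Every compact subset of $\Omega$ lies in such a set $O$, and the $L^1$ bound follows.

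Next we pass to $L^2$. Let $E_1\subset\Omega$ be compact. On a locally compact $\RCD(K,\infty)$ space there is a Lipschitz function $\eta$ with compact support in $\Omega$ such that $\eta=1$ near $E_1$ and $\Delta\eta\in L^\infty$, see \cite[Lemma 6.7]{AMS}. Let $\phi\in L^2(X)$ vanish outside $E_1$. By \eqref{commutator} and an integration by parts,
\[
\int u\phi\,dm=\int\eta u\,P_T\phi\,dm+\int_0^T\!\!\int u\big(2\langle\nabla\eta,\nabla P_t\phi\rangle+P_t\phi\,\Delta\eta\big)\,dm\,dt.
\]
The last integrand vanishes outside a compact set $E_2$ disjoint from $E_1$. We cover $E_2$ by finitely many small balls and apply Lemma \ref{pointwise}(b), after scaling, to the functional $\varphi\mapsto\int\phi\varphi\,dm$. For a small fixed $T$, this bounds $|P_t\phi|+|DP_t\phi|$ on $E_2$ by a multiple of $\norm\phi_{L^2}$, uniformly in $t\le T$. Lemma \ref{pointwise}(a) bounds $P_T\phi$ on $\supp\eta$ in the same way. By duality, $\norm u_{L^2(E_1)}\le C'\norm u_{L^1(\supp\eta)}$ with $C'$ independent of $u$.

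By Theorem \ref{main}, the elements of $\mathcal H$ are now locally uniformly bounded and locally uniformly Lipschitz. Their locally uniform limits are harmonic, by weak convergence of the gradients. Hence $\mathcal H$ is compact. Its elements are positive by Corollary \ref{strong}, so $\sup_Eu/\inf_Eu$ is bounded on $\mathcal H$. By the same corollary, every nonzero nonnegative harmonic function is a multiple of an element of $\mathcal H$.
\end{proof}

\begin{remark}
Unlike Theorem \ref{main}, Theorem \ref{harnack} fails without local compactness. For Ornstein--Uhlenbeck processes this phenomenon was found in \cite{BG}. Here is a version on an $\RCD(0,\infty)$ space.

Let $X=\R^3\times\ell^2$ with the Hilbert distance, and let $m$ be the product of $\mathcal L^3$ and the centered Gaussian measures of variances $j^{-2}$, $j\ge1$. Let $k^j_t$ be the heat kernel of $\partial_a^2-j^2a\,\partial_a$ with respect to its invariant probability measure. The Green function
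\[
u_j(x,a):=\int_0^\infty(4\pi t)^{-3/2}e^{-|x|^2/4t}\,k_t^j(a_j,j)\,dt
\]
depends on four coordinates, and it is positive and harmonic in $B_j(0)$. Mehler's formula gives
\[
k^j_t(0,j)=\sqrt{1+\omega}\,e^{-j^4\omega/2},\qquad\omega:=\big(e^{2j^2t}-1\big)^{-1}.
\]
This quantity is at most $1$ and tends to $1$ as $j\to\infty$. Thus $u_j(x,0)\le1/(4\pi|x|)$, whereas $u_j(0,0)\to\infty$ by Fatou's lemma. In particular, \eqref{estinf} cannot be strengthened to a bound for $|D\log u|$ in terms of $R$ and $\cN$.
\end{remark}

\end{document}
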